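# Selberg integral and modular forms

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper shows that the periods and Galois representations of elliptic modular forms, of every weight $k\ge2$ and every level, come from abelian coverings of the moduli spaces of points on $\mathbf P^1$.

We begin with the coverings. Let $U_n=M_{0,n+3}$ be the space of $(t_1,\dots,t_n)$ on which the *basic units* $t_i$, $1-t_i$, $t_j-t_i$ $(i<j)$ do not vanish. Let $X_{n,M}$ be the abelian covering of $U_n\otimes\mathbf Q(\mu_M)$ obtained by adjoining their $M$-th roots. Its period integrals are the Selberg integrals with rational exponents,
$$
\int_{0<t_1<\dots<t_n<1}\ \prod_i t_i^{a_i}(1-t_i)^{b_i}\prod_{i<j}(t_j-t_i)^{c_{ij}}\,dt_1\cdots dt_n .
$$
Let $\mathcal S$ be the $\overline{\mathbf Q}$-span of the convergent integrals of this form, for all $n\geq0$, and put $R=\mathcal S[1/\pi]$.

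Terasoma [T] proved that the Taylor coefficients of suitably normalized Selberg integrals at the origin are combinations of multiple zeta values. Brown [B1] proved the corresponding statement for the periods of $M_{0,n}$. These theorems describe an infinitesimal neighbourhood of the trivial covering. We ask what the coverings themselves contain. For $n=1$ they are the Fermat curves, and the answer is beta values and Jacobi sums.

On the modular side we consider the *multiple modular values* of Manin [M] and Brown [B2]. They are the regularized iterated integrals, between cusps, of forms $f(\tau)\tau^jd\tau$. Here $f$ is a weakly holomorphic modular form of weight $k$ on a congruence subgroup, with algebraic Fourier coefficients, and $0\le j\le k-2$ (see §2.2). We prove two main theorems.

**Theorem 1.1.**

1. *Every multiple modular value, of any level, belongs to $R$. In particular, $R$ contains the critical values $L(f,m)$, $1\le m\le k-1$, of every newform $f$ of weight $k\ge2$. It also contains the periods and quasi-periods of every elliptic curve over $\mathbf Q$.*
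2. *For every integer $m\ge k$ there is a Dirichlet character $\chi$ such that $L(f\otimes\chi,1)\neq0$ and $L(f,m)L(f\otimes\chi,1)\in R$.*

*Consequently $L(f,m)$ is a quotient of two elements of $\mathcal S$ for every integer $m\ge1$.*

For $N\ge3$, let $A_g(N)$ be the moduli scheme over $\mathbf Q$ of principally polarized abelian varieties of dimension $g$ with full level $N$ structure. Let $\mathcal H$ be the relative $H^1$ of the universal family, with coefficients in $\overline{\mathbf Q}_\ell$.

**Theorem 1.2.** *Let $g=1$ or $2$, and let $i,k\geq 0$. Every irreducible subquotient of the $\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$-module $H^i_c(A_g(N)\otimes_{\mathbf Q}\overline{\mathbf Q},\mathcal H^{\otimes k})$ is a Tate twist of a subquotient of $H^*_c(X_{n,M}\otimes_{\mathbf Q}\overline{\mathbf Q},\overline{\mathbf Q}_\ell)$ for some $n$ and $M$.*

By Deligne's construction [De], the case $g=1$ includes the Galois representation of every newform of weight at least 2. The case $g=2$ covers the cohomology of Siegel modular threefolds.

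The congruence coverings of $M_{0,4}$ are in general not solvable, so one needs a way to reach them from abelian coverings. The simplest instance is the following identity. With Jacobi's theta constant $\theta_3$ and the modular function $\lambda=\lambda(\tau)$, we have
$$
\frac{\theta_3(2n\tau)}{\theta_3(\tau)}
=\frac{(1-\lambda)^{n/2}}{c}\int_{[0,1]^n}\prod_i\bigl(s_i(1-s_i)(1-\lambda s_i)\bigr)^{\frac1{4n}-1}\prod_{i<j}|s_i-s_j|^{\frac1n}\,ds ,
$$
where $c$ is the value of the integral at $\lambda=0$. For $n=1$ this is Landen's transformation. The level grows with the dimension of the integral.

Formulas of this shape were proposed by Mukhi, Panda and Sen [MPS1] for characters of rational conformal field theories; see also [MPS2]. The differential equation behind them goes back to Aomoto [A], and its transformation to the torus is the one used in [FLNO]. Hypergeometric expressions for $L$-values and Galois representations are known for particular modular forms, for example in [RWZ] and [GLRT]. We know of no earlier result that covers all forms of all levels. We do not know whether the theorems extend to all noncongruence subgroups.

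The proofs are organized as follows. In Section 2 we introduce a ring of functions of $\lambda$, given by Selberg integrals, which is closed under integration. In Section 3 we show that it contains all modular functions. In Section 4 we show that the level structures on hyperelliptic Jacobians of any genus occur in direct images of Kummer sheaves. That section uses the integrals of Schechtman and Varchenko [SV] and a theorem of Rowell and Wenzl [RW]. The main theorems are proved in Section 5.

## 2. Preliminary

### 2.1. Selberg functions

A *chamber* is a connected component of $U_n(\mathbf R)$. A *monomial* is a product of rational powers of the absolute values of the basic units. The symmetric group $\mathfrak S_{n+3}$ acts on $U_n$. It is transitive on chambers and preserves the set of densities (monomial)$\cdot|dt|$. Hence a convergent integral of a monomial over any chamber belongs to $\mathcal S$.

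A *Selberg function* of $\lambda\in(0,1)$ is a convergent integral of a monomial over the slice $t_1=\lambda$ of a chamber. Let $\mathcal F$ be the $\overline{\mathbf Q}[1/\pi]$-span of the Selberg functions.

**Lemma 2.1.**

1. *$\mathcal S$ is a ring, and $\mathcal F$ is an $R$-algebra containing $\log\lambda$ and $\lambda^a(1-\lambda)^b$ for $a,b\in\mathbf Q$. It is stable under complex conjugation and under $\lambda\mapsto1-\lambda$. Moreover $\log2\in R$.*
2. *Let $F\in\mathcal F$. For all sufficiently large integers $e$ and all $l\ge0$,*
$$
\int_0^\lambda x^e(\log x)^lF(x)\,dx\in\mathcal F,\qquad \int_0^1x^e(1-x)^eF(x)\,dx\in R .
$$
*In particular, the constants in $\mathcal F$ are the elements of $R$.*
3. *If $x_i,y_j$ are positive rationals with $\sum x_i=\sum y_j$, then $\prod\Gamma(x_i)/\prod\Gamma(y_j)$ is a unit of $R$.*

*Proof.* 1. A product of chambers, or a fibre product over $(0,1)$, is a finite union of chambers up to a null set. This gives closure under multiplication. The remaining assertions follow from the substitution $t_i\mapsto1-t_i$ and the formulas
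$$
-\log\lambda=\int_\lambda^1\frac{dt}t,\qquad \pi=B(\tfrac12,\tfrac12),\qquad 2\pi\log2=\int_0^1\frac{-\log t\,dt}{\sqrt{t(1-t)}} .
$$

2. We may assume that $F$ is a Selberg function. Take the piecewise linear homeomorphism of $\mathbf R$ that fixes the complement of $(0,1)$ and sends $1/2$ to $\lambda$. It multiplies distances by factors between $2\min(\lambda,1-\lambda)$ and $2$. Thus $F$ is bounded by a constant times a power of $1/(\lambda(1-\lambda))$. Both integrals therefore converge for large $e$, and they have the required form by Fubini's theorem.

3. The product $\prod\Gamma(x_i)$ is $\Gamma(\sum x_i)$ times a product of beta values. So it suffices to invert $B(a,b)$ for positive rationals $a,b$. If one of $a,b,a+b$ is an integer, then $B(a,b)$ lies in $\mathbf Q^\times\cup\overline{\mathbf Q}^\times\pi$. Otherwise the reflection formula gives $B(a,b)B(e-a,e-b)\in\overline{\mathbf Q}^\times\pi$ for a large integer $e$. ∎

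Recall Selberg's formula
$$
\begin{aligned}
S_m(\alpha,\beta,\rho)&=\int_{[0,1]^m}\prod_i s_i^{\alpha-1}(1-s_i)^{\beta-1}\prod_{i<j}|s_i-s_j|^{2\rho}\,ds\\
&=\prod_{j=0}^{m-1}\frac{\Gamma(\alpha+j\rho)\Gamma(\beta+j\rho)\Gamma(1+(j+1)\rho)}{\Gamma(\alpha+\beta+(m+j-1)\rho)\Gamma(1+\rho)} .
\end{aligned}
$$
By part 3, $S_m(\alpha,\beta,\rho)$ is a unit of $R$ for positive rationals $\alpha,\beta,\rho$.

### 2.2. Multiple modular values

Put $q=e^{\pi i\tau}$. Let $\theta_1(z),\dots,\theta_4(z)$ be Jacobi's theta functions, with $\theta_3(z)=\sum q^{m^2}e^{2\pi imz}$. From now on $\theta_i$ without an argument means the value at $z=0$. We have
$$
\lambda=\frac{\theta_2^4}{\theta_3^4}=16q+\cdots,\qquad 1-\lambda=\frac{\theta_4^4}{\theta_3^4},\qquad \frac{d\lambda}{d\tau}=\pi i\,\theta_3^4\,\lambda(1-\lambda).\tag{2.1}
$$
The function $\lambda$ identifies the positive imaginary axis with $(0,1)$.

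Following [BZ], but allowing poles at the cusp, we call a holomorphic function $F$ on the upper half plane *admissible* if near $i\infty$ it is a polynomial in $\tau$ whose coefficients are meromorphic Laurent series in some $q^{1/M}$. Its constant term $\mathrm{CT}(F)$ is the coefficient of $\tau^0q^0$. One can equally expand $F$ in $\log\lambda$ and $\lambda^{1/M}$. Since $\pi^{\pm1}$ and $\log2$ lie in $R$, one expansion has coefficients in $R$ if and only if the other does.

A *modular differential* is a $\overline{\mathbf Q}$-linear combination of the forms $f(\tau)\tau^jd\tau$ of the introduction. The space of modular differentials is stable under $SL_2(\mathbf Z)$. Given modular differentials $\omega_1,\dots,\omega_r$, define admissible functions by
$$
I_0=1,\qquad dI_s=I_{s-1}\omega_s,\qquad \mathrm{CT}(I_s)=0\quad(1\le s\le r).
$$
The *multiple modular values* are the numbers $\mathrm{CT}(I_r\circ\gamma)$ for $\gamma\in SL_2(\mathbf Z)$. For cusp forms they are the ordinary iterated integrals from $i\infty$ to $\gamma(i\infty)$.

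Let $\mathcal G$ be the set of admissible functions $F$ with the following properties.

1. The expansion of $F$ has coefficients in $R$.
2. On the imaginary axis, $F$ and all its derivatives with respect to $\lambda$ belong to $\mathcal F$.
3. $F$ satisfies a nonzero linear differential equation over $\overline{\mathbf Q}(\lambda)$.

This is an $R$-algebra containing $A=\overline{\mathbf Q}[\lambda^{\pm1},(1-\lambda)^{-1}]$. It also contains $\theta_3^2$ and $\tau\theta_3^2$. Indeed,
$$
\theta_3^2=\frac1\pi\int_0^1\frac{ds}{\sqrt{s(1-s)(1-\lambda s)}},
$$
and the substitution $t=\lambda s$ puts this function and its derivatives in $\mathcal F$. The function $-i\tau\theta_3^2$ is obtained by replacing $\lambda$ with $1-\lambda$.

**Lemma 2.2.** *If $F\in\mathcal G$, then every primitive of $F\,d\lambda$ with constant term in $R$ belongs to $\mathcal G$.*

*Proof.* Write the equation of $F$ as $\sum_{i=0}^d\lambda^ip_i(D)F=0$, where $D=\lambda\,d/d\lambda$ and $p_0\ne0$. Put $J(s)=\int_0^\lambda x^{s-1}F(x)\,dx$. By the expansion of $F$ at $0$, it continues meromorphically in $s$. Integration by parts gives
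$$
\sum_{i=0}^dp_i(-s-i)J(s+i)=\lambda^s\sum_lr_l(s,\lambda)D^lF
$$
with finitely many $r_l\in\overline{\mathbf Q}[s,\lambda]$.

By Lemma 2.1, the Taylor coefficients of $J$ at large integers lie in $\mathcal F$. By descending induction, so do its Laurent coefficients at every integer. The constant Laurent coefficient at $s=1$ is the primitive obtained by integrating the expansion of $F$ term by term. Its expansion has coefficients in $R$, so it belongs to $\mathcal G$. The other primitives in question differ from it by elements of $R$. ∎

## 3. Selberg integral

### 3.1. The differential equation

Fix $n\ge1$ and put
$$
\rho=\frac1{2n},\qquad a=\frac\rho2-1,\qquad \varphi(t)=t(t-1)(t-\lambda),
$$
$$
\Phi=\prod_{i=1}^n|\varphi(t_i)|^a\prod_{i<k}|t_i-t_k|^{2\rho},\qquad p=\prod_{i=1}^n(t_i-x).
$$
For $0\le j\le n$ define
$$
P_j(x,\lambda)=\int_{(0,\lambda)^j\times(1,\infty)^{n-j}}p\,\Phi\,dt_1\cdots dt_n .
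$$
The integral converges, since $a>-1$, $\rho>0$, and the integrand has degree $-1-\rho/2$ in each $t_i$. It is a polynomial of degree $n$ in $x$ with coefficients in $\mathcal F$.

**Proposition 3.1.** *Each $P_j$ satisfies*
$$
\lambda(\lambda-1)\,\partial_\lambda P=\mathcal LP,\tag{3.1}
$$
*where*
$$
\mathcal L=\rho\,\varphi(x)\,\partial_x^2+\Bigl(\frac\rho2\varphi'(x)-x(x-1)\Bigr)\partial_x+\frac{2n-1}4(x-\lambda).
$$

*Proof.* We may assume $x<0$. Put $v(t)=t(t-1)(x-\lambda)/(x-t)$. Then $v(0)=v(1)=0$ and $v(\lambda)=\lambda(\lambda-1)$, and
$$
\frac{v(t)-v(t')}{t-t'}=\frac{\varphi(x)}{(x-t)(x-t')}-(x-\lambda),
$$
$$
v'(t)+\frac{v(t)}{t-x}=\frac{\varphi'(x)-x(x-1)}{x-t}-2(x-\lambda).
$$
Apply the first identity with $t'=0,1,\lambda,t_k$, and write $w_i=1/(x-t_i)$. We find that
$$
\lambda(\lambda-1)\partial_\lambda(p\Phi)+\sum_i\partial_{t_i}\bigl(v(t_i)p\Phi\bigr)\tag{3.2}
$$
equals $p\Phi$ times
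$$
2\rho\varphi(x)\sum_{i<k}w_iw_k+\bigl((a+1)\varphi'(x)-x(x-1)\bigr)\sum_iw_i-n\bigl(3a+2+\rho(n-1)\bigr)(x-\lambda).
$$
That is, (3.2) equals $(\mathcal Lp)\Phi$.

Now substitute $t_i=\lambda s_i$ for $i\le j$ and differentiate under the integral sign. This gives
$$
\lambda(\lambda-1)\partial_\lambda P_j=\int\Bigl(\lambda(\lambda-1)\partial_\lambda(p\Phi)+\sum_{i\le j}\partial_{t_i}\bigl((\lambda-1)t_i\,p\Phi\bigr)\Bigr)dt .
$$
The integrand differs from (3.2) by $\sum_i\partial_{t_i}(v_i\,p\Phi)$, where $v_i=v(t_i)-(\lambda-1)t_i$ for $i\le j$ and $v_i=v(t_i)$ for $i>j$. The function $v_i$ vanishes at the finite endpoints of the interval of $t_i$, and $v_ip\Phi$ has degree $-\rho/2$ at infinity. Since $a>-1$ and $\rho>0$, each term $\partial_{t_i}(v_ip\Phi)$ is absolutely integrable, and its integral in $t_i$ is zero. ∎

The operator $\mathcal L$ preserves the polynomials of degree at most $n$. On their coefficients, (3.1) is a linear system of rank $n+1$ with matrix over $A$.

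### 3.2. Theta functions

For $0\le j\le n$ put
$$
\Theta_j(z)=\sum_{m\equiv\pm j\ (2n)}q^{m^2/2n}e^{2\pi imz},
$$
where each integer $m$ is counted once. Put
$$
u=\pi\theta_3^2z,\qquad x=\lambda\,\mathrm{sn}^2u=\lambda^{1/2}\frac{\theta_1(z)^2}{\theta_4(z)^2},\qquad
T_j=\theta_3^{2n-1}\frac{\Theta_j(z)}{\theta_4(z)^{2n}} .
$$
The function $T_j$ is even and elliptic in $z$. Its only pole is at $\tau/2$ and has order at most $2n$. Hence it is a polynomial $T_j(x,\lambda)$ of degree at most $n$ in $x$.

**Theorem 3.2.** *Let $\varepsilon_0=1$ and $\varepsilon_j=2$ for $j>0$. Then $P_j=c_jT_j$, where*
$$
c_j=\varepsilon_j^{-1}\,16^{\rho j^2}\,S_j\bigl(1+\tfrac\rho2,\tfrac\rho2,\rho\bigr)\,S_{n-j}\bigl(\tfrac\rho2,\tfrac\rho2,\rho\bigr)\in R^\times .
$$

*Proof.* We first show that $T_j$ solves (3.1). Let $\delta=\frac{4i}{\pi\theta_3^4}\partial_\tau$, taken at fixed $z$. The heat equations and (2.1) read
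$$
\delta\theta_i(z)=\partial_u^2\theta_i(z),\qquad 2n\,\delta\Theta_j=\partial_u^2\Theta_j,\qquad \delta\lambda=4\lambda(\lambda-1).
$$
Put $h=\partial_u\log\theta_4(z)$. Jacobi's formulas give $x_u^2=4\varphi(x)$ and $h_u=h_u|_{u=0}-x$. Therefore
$$
h_u=\delta\log\theta_4-x=\delta\log\theta_3+\lambda-x.\tag{3.3}
$$
For $F=\theta_4(z)^\kappa Q(x,\lambda)$, the equation $\kappa\,\delta F=\partial_u^2F$ is equivalent to
$$
\kappa(\kappa-1)h_uQ+\kappa(\delta x-2hx_u)Q_x+4\kappa\lambda(\lambda-1)Q_\lambda=4\varphi Q_{xx}+2\varphi'Q_x.\tag{3.4}
$$
Take first $\kappa=1$ and $F=\theta_1(z)$, so that $Q=\lambda^{-1/4}x^{1/2}$. This gives $\delta x-2hx_u=4x(x-1)$. Then take $\kappa=2n$ and $Q=\theta_3^{1-2n}T_j$. By (3.3), equation (3.4) becomes (3.1).

The $T_j$ are linearly independent, so they form a basis of the solutions. Write $P_j=\sum_kc_{jk}T_k$ with constants $c_{jk}$, and let $\lambda\to0$.

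We have $T_k(0,\lambda)\sim\varepsilon_k(\lambda/16)^{\rho k^2}$. The substitutions $t_i=\lambda s_i$ $(i\le j)$ and $t_i=1/s_i$ $(i>j)$ give
$$
P_j(0,\lambda)\sim\lambda^{\rho j^2}S_j\bigl(1+\tfrac\rho2,\tfrac\rho2,\rho\bigr)S_{n-j}\bigl(\tfrac\rho2,\tfrac\rho2,\rho\bigr).\tag{3.5}
$$
Hence $c_{jk}=0$ for $k<j$.

Evaluation at $z=\tau/2$ shows that the coefficient of $x^n$ in $T_k$ is $(-1)^n\lambda^{-n/2}T_{n-k}(0,\lambda)$. It has exact order $\rho k^2-k$ in $\lambda$, which is strictly decreasing for $0\le k\le n$. The coefficient of $x^n$ in $P_j$ has order $\rho j^2-j$, by the same substitutions as before. Hence $c_{jk}=0$ for $k>j$. Finally (3.5) determines $c_{jj}$. ∎

The identity in the introduction is the case $j=0$, $z=0$.

### 3.3. Modular functions

**Proposition 3.3.** *Every modular differential has the form $F\,d\lambda$ with $F\in\mathcal G$.*

*Proof.* Let $n\ge2$, and let $B$ be the $A$-algebra generated by the coefficients of the polynomials $T_0,\dots,T_n$. By the transformation laws of theta functions, these coefficients are weakly holomorphic modular functions on a congruence subgroup. Their Fourier coefficients are algebraic, as one sees by interpolating at rational values of $z$. By (3.1), $B$ is stable under $d/d\lambda$. By Theorem 3.2, $B\subset\mathcal F$. Hence $B\subset\mathcal G$.

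Let $\Gamma'\subset\Gamma(2)$ be the subgroup fixing $B$ pointwise. It is the kernel of the monodromy of (3.1), so it is normal. We claim that $\Gamma'\subset\pm\Gamma(n)$.

Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma'$. It fixes $(\Theta_n(0)/\Theta_0(0))^4=\lambda(2n\tau)$, so $4n\mid c$. When $2\mid b$ and $4n\mid c$, the matrix $\gamma$ transforms $\Theta_1(0)/\Theta_0(0)$ into a root of unity times $\Theta_a(0)/\Theta_0(0)$, the index being read modulo $2n$ and up to sign [Sh1, Proposition 2.1]. Comparing orders in $q$ gives $a\equiv d\equiv\pm1\pmod{2n}$. The conjugate of $\gamma$ by $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ lies in $\Gamma'$ and has lower left entry $c+2(a-d)-4b$. This entry is divisible by $4n$, so $n\mid b$. The claim follows.

Let $B'$ be the $\mathbf C$-algebra of weakly holomorphic modular functions for $\Gamma'$. It is finite over $A\otimes\mathbf C$. By Galois theory it has the same fraction field as $B\otimes\mathbf C$. So $B'/(B\otimes\mathbf C)$ is a finitely generated torsion module over $A\otimes\mathbf C$ with a connection, and is therefore zero. Applying a $\overline{\mathbf Q}$-linear projection $\mathbf C\to\overline{\mathbf Q}$ to Fourier coefficients, we see that $B$ contains every weakly holomorphic modular function of level $n$ with algebraic coefficients.

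Now let $f$ have weight $k$, and let $0\le j\le k-2$. Then $f/\theta_3^{2k}$ is such a function for some $n$. By (2.1),
$$
f(\tau)\tau^jd\tau=\frac f{\theta_3^{2k}}\,(\theta_3^2)^{k-2-j}(\tau\theta_3^2)^j\,\frac{d\lambda}{\pi i\,\lambda(1-\lambda)} ,
$$
which has the required form. ∎

## 4. Cohomological Preliminaries

### 4.1. Statement of the result

In this section, sheaves are lisse $\overline{\mathbf Q}_\ell$-sheaves on $U_m\otimes K$. Here $K=\mathbf Q(\mu_M)$ is a cyclotomic field, which we enlarge whenever necessary. A *constituent* is an irreducible subquotient. A *Kummer sheaf* on $U_n$ is the rank one sheaf given by a character of the Galois group of $X_{n,M}$.

The units of $U_n$ over $\mathbf Z$ are, up to sign, products of powers of the basic units. Hence $\mathfrak S_{n+3}$ preserves the class of Kummer sheaves.

We write $\pi:U_n\to U_m$ for the forgetful maps. They have smooth compactifications with relative normal crossing boundary, so $R^i\pi_!$ preserves lisse sheaves.

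Let $\mathcal C_m$ be the class of sheaves on $U_m$ whose constituents, for $K$ large enough, are Tate twists of constituents of sheaves $R^i\pi_!\mathcal K$, with $\mathcal K$ a Kummer sheaf on some $U_n$. It is stable under subquotients, extensions and the action of $\mathfrak S_{m+3}$.

Fix an isomorphism $\overline{\mathbf Q}_\ell\simeq\mathbf C$. We call a local system on $U_m(\mathbf C)$ *topologically Selberg* if its constituents occur in the local systems underlying such $R^i\pi_!\mathcal K$.

For $g\ge1$, let $C\to U_{2g-1}$ be the family of smooth projective curves
$$
y^2=t(t-1)(t-t_1)\cdots(t-t_{2g-1}).
$$

**Theorem 4.1.** *For all $g$ and $N$, every sheaf on $U_{2g-1}$ whose monodromy factors through the action on $H^1(C,\mathbf Z/N)$ belongs to $\mathcal C_{2g-1}$.*

### 4.2. Several lemmata

**Lemma 4.2.**

1. *The classes $\mathcal C_m$ are stable under tensor products and under $\pi^*$. Topologically Selberg local systems are stable under tensor products.*
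2. *The classes $\mathcal C_m$ are stable under $R^i\pi_!$.*
3. *The class $\mathcal C_0$ is stable under duals.*

*Proof.* 1. Stratify $U_n\times_{U_m}U_{n'}$ by the coincidences between the two sets of coordinates. Each stratum is some $U_k$, and an exterior product of Kummer sheaves restricts to a Kummer sheaf on it. The assertions follow from the Künneth formula, base change and excision.

2. It suffices to treat $p:U_{m+1}\to U_m$. Let $\mathcal E^i=R^i\pi_!\mathcal K$ on $U_{m+1}$. We have $R^0p_!=0$. The functor $R^2p_!$ is, up to a Tate twist, the functor of coinvariants under the fundamental group of the fibre. So a constituent $\mathcal V$ of $\mathcal E^i$ with $R^2p_!\mathcal V\ne0$ has the form $p^*\mathcal V'$. We first show that $\mathcal V'\in\mathcal C_m$.

Choose a nontrivial Kummer sheaf $\mathcal K'$, attached to a root of $t_{m+1}$, such that $R^2p_!$ vanishes on all subquotients of all $\mathcal E^i\otimes\mathcal K'$. This excludes only finitely many choices. Then $R^1p_!$ is exact on these subquotients, and
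$$
R^1p_!(\mathcal E^i\otimes\mathcal K')=R^{i+1}(p\pi)_!(\mathcal K\otimes\pi^*\mathcal K').
$$
Hence $\mathcal V'\otimes R^1p_!\mathcal K'\in\mathcal C_m$. Since $\mathcal K'$ has no cohomology on $\mathbf G_m$, the sheaf $R^1p_!\mathcal K'$ is the sum of its restrictions to $t_{m+1}=1,t_1,\dots,t_m$. The first of these is trivial, so $\mathcal V'\in\mathcal C_m$.

It follows that $R^2p_!$ sends all subquotients of the $\mathcal E^i$ into $\mathcal C_m$. Modulo $\mathcal C_m$, the functor $R^1p_!$ is therefore exact on them, and $R^1p_!\mathcal E^i$ agrees with $R^{i+1}(p\pi)_!\mathcal K$. So $R^1p_!\mathcal V\in\mathcal C_m$ for every constituent $\mathcal V$.

3. By Poincaré duality, it suffices to show that $H^i(U_n,\mathcal K)\in\mathcal C_0$. Let $j:U_n\to\overline M_{0,n+3}$ be the inclusion, and let $Z$ be a boundary stratum. It is a product of spaces $U_k$. If $\mathcal K$ ramifies along a boundary divisor containing $Z$, then $Rj_*\mathcal K$ vanishes on $Z$.

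Otherwise $\mathcal K$ extends across $Z$, and $R^sj_*\mathcal K|_Z$ is a sum of copies of $\mathcal K|_Z(-s)$. The divisors through $Z$ have local equations which are cross-ratios. So $\mathcal K$ can be defined by a root of a unit of $U_n$ that is also a unit along $Z$, over $\mathbf Z$. Hence $\mathcal K|_Z$ is an exterior product of Kummer sheaves. We conclude by excision and part 1. ∎

**Lemma 4.3.** *Let $\Psi$ be a product of rational powers of the basic units of $U_n$. For $h\in\mathbf C$, let $\mathcal K_h$ be the local system of branches of $\Psi^h$. Let $\mathcal V_h$ be local systems on $U_m(\mathbf C)$ whose monodromy matrices are entire in $h$. Suppose that $\mathcal V_h$ is a subquotient of $R^i\pi_!\mathcal K_h$ for uncountably many $h$. Then $\mathcal V_h$ is topologically Selberg for every $h\in\mathbf Q$.*

*Proof.* The $\mathcal K_h$ are specializations of one local system over $\mathbf C[z^{\pm1}]$, where $z=e^{2\pi ih/e}$ for a suitable integer $e$. Let $E$ be its $R^i\pi_!$ modulo torsion. This is a local system of free modules of finite rank. By the universal coefficient sequence, $E_h$ is always a subquotient of $R^i\pi_!\mathcal K_h$, with equality outside a countable set.

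Let $b\in\mathbf C[\pi_1(U_m(\mathbf C))]$. Its characteristic polynomial on $\mathcal V_h$ divides that on $E_h$ for uncountably many $h$, and hence for all $h$. Suppose that a constituent of $\mathcal V_h$ does not occur in $E_h$. By the density theorem, some $b$ acts as 1 on that constituent and as 0 on all constituents of $E_h$. This contradicts the divisibility. ∎

### 4.3. Proof of Theorem 4.1

We may assume that $N\ge8$ is even. Put $n=2g+2$ and $\zeta=e^{\pi i/N}$. Embed $U_{2g}$ in the configuration space of $n$ points of $\mathbf C$ by $(0,1,t_1,\dots,t_{2g})$. Let $S$ be the sum of the two half-spin modules of $\mathfrak{so}_N$. We use three published results.

**(a) Integral solutions** ([SV], [V]; see also [BBM, §1.5]). Consider the KZ equation with parameter $h=1/\kappa$, with values in the singular vectors of a given weight in a tensor product of finite-dimensional irreducible modules. For generic $h$, all its solutions are given by the hypergeometric integrals. Thus its local system is a quotient of some $R^i\pi_!\mathcal K_h$, where $\Psi$ is the master function.

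**(b) The Drinfeld–Kohno theorem** ([K], [Dr]). For generic $h$, the monodromy of the KZ equation on $S^{\otimes n}$ is the $R$-matrix representation of the quantum group with parameter $e^{\pi ih}$.

**(c) Gaussian representations** [RW]. Let $\mathbf T$ be the algebra generated by $u_1,\dots,u_{n-1}$ with relations
$$
u_i^{2N}=1,\qquad u_iu_{i+1}=\zeta u_{i+1}u_i,\qquad u_iu_j=u_ju_i\quad(|i-j|>1).
$$
Let $E$ be the endomorphism algebra of $S^{\otimes n}$ in the fusion category $O(N)_2$. It is a semisimple quotient of the commutant of $U_\zeta(\mathfrak{so}_N)\rtimes\mathbf Z/2$ on $S^{\otimes n}$. The braid group has finite image in $E^\times$. There is an embedding $E\subset\mathbf T$ under which the generator $\sigma_i$ becomes a scalar multiple of
$$
r_i=\sum_{j\bmod2N}\xi^{j^2}u_i^j ,
$$
where $\xi$ is a suitable primitive $4N$-th root of unity.

*Step 1: the topological statement.* By (a) and Lemma 4.3, the KZ system on $S^{\otimes n}$ at $h=1/N$ is topologically Selberg on $U_{2g}$. The characters of the two representations in (b) are entire in $h$, so they also agree at $h=1/N$. Thus the $R$-matrix representation at $\zeta$ is topologically Selberg.

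The commutant acts faithfully on $S^{\otimes n}$, so each simple $E$-module is a constituent of $S^{\otimes n}$. Hence $E$, with $\pi_1(U_{2g}(\mathbf C))$ acting by left multiplication, is topologically Selberg. By Burnside's theorem and Lemma 4.2, so is every representation of the finite image of this group in $E^\times$.

We identify a quotient of this image, in the manner of [GJ]. Write $\zeta=\xi^{2c}$, with $c$ a unit modulo $2N$. Completing the square gives
$$
r_iu_{i\pm1}r_i^{-1}=\xi^{-c^2}u_{i\pm1}u_i^{\mp c},
$$
and $r_i$ commutes with the other generators. So $\sigma_i$ acts on the exponents of monomials by the transvection $e_{i\pm1}\mapsto e_{i\pm1}\mp ce_i$ of $(\mathbf Z/2N)^{n-1}$. The braid relation forces $c^2=1$, and the rescaling $e_i\mapsto c^ie_i$ removes $c$.

The result is the Picard–Lefschetz action on $\Lambda/2N$. Here $\Lambda$ is the first homology of the affine curve
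$$
C':\ y^2=t(t-1)(t-t_1)\cdots(t-t_{2g}).
$$
Let $\mathfrak G$ be the image of $\pi_1(U_{2g}(\mathbf C))$ in $GL(\Lambda/2N)$. We have shown that every representation of $\mathfrak G$ is topologically Selberg.

*Step 2: the group $\mathfrak G$.* The radical of the intersection form on $\Lambda$ has rank one, and the quotient is $H=H_1(\overline{C'},\mathbf Z)$. The pure braid group maps onto the group of automorphisms of $\Lambda$ that preserve the form, fix the radical, and are trivial modulo 2 ([AC]; see also [BM]). The pure braid group is the product of $\pi_1(U_{2g}(\mathbf C))$ and its centre. The centre acts trivially because $n$ is even. Hence
$$
\mathfrak G=\mathrm{Hom}(H,2\mathbf Z/2N\mathbf Z)\rtimes\ker\bigl(Sp(H/2N)\to Sp(H/2)\bigr).
$$
A central element commutes with the first factor. So the centre $Z(\mathfrak G)$ acts trivially on $H/N$.

If $K\supset\mu_{2N}$, the arithmetic fundamental group has the same image $\mathfrak G$. It preserves the intersection form. It fixes the radical, since the two points at infinity of $C'$ are rational. It acts trivially modulo 2, since $H^1(C',\mu_2)$ is generated by the classes of $t$, $t-1$ and the $t-t_i$.

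*Step 3: descent to $K$.* Let $V$ be an irreducible representation of $\mathfrak G$. By Step 2 it is a geometrically irreducible sheaf on $U_{2g}\otimes K$. By Step 1 it occurs geometrically in an irreducible sheaf $\mathcal E\in\mathcal C_{2g}$. By Clifford's theorem $\mathcal E$ is geometrically semisimple. Thus the Galois module $W=\mathrm{Hom}_{\rm geom}(V,\mathcal E)$ is nonzero, and $V\otimes W\in\mathcal C_{2g}$.

In the same way $V^\vee\otimes W'\in\mathcal C_{2g}$ for some $W'\ne0$. Therefore
$$
\mathrm{End}(V)\otimes W\otimes W'\in\mathcal C_{2g}.
$$
This sheaf contains the geometrically constant sheaf $W\otimes W'$. Taking top cohomology gives $W\otimes W'\in\mathcal C_0$. By Lemma 4.2 we may tensor with its dual, and we obtain $\mathrm{End}(V)\in\mathcal C_{2g}$.

The sum of all the $\mathrm{End}(V)$ is a faithful representation of $\mathfrak G/Z(\mathfrak G)$. So every representation of this quotient lies in $\mathcal C_{2g}$. By Step 2, this includes all representations that factor through the action on $H/N$.

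Finally let $p:U_{2g}\to U_{2g-1}$ forget the point $\infty$. The curve $\overline{C'}$ is the twist of $p^*C$ by the square root of a product of basic units, up to sign. So for $\mathcal V$ as in the theorem, $p^*\mathcal V$ is trivialized by the level $N$ covering for $\overline{C'}$ together with a Kummer double covering. Hence $p^*\mathcal V\in\mathcal C_{2g}$, and $\mathcal V(-1)=R^2p_!p^*\mathcal V\in\mathcal C_{2g-1}$. ∎

## 5. Proof of the Main Theorems

### 5.1. Iterated integrals

Let $\mathcal M$ be the $R$-algebra of functions $F$ such that $F\circ\gamma\in\mathcal G$ for all $\gamma\in SL_2(\mathbf Z)$.

**Lemma 5.1.** *Let $F\in\mathcal M$, and let $\omega$ be a modular differential. Then the primitive $I$ of $F\omega$ with $\mathrm{CT}(I)=0$ belongs to $\mathcal M$.*

*Proof.* By Proposition 3.3 and Lemma 2.2, for every $\gamma$ we have $I\circ\gamma\in\mathcal G+c_\gamma$ with a constant $c_\gamma\in\mathbf C$, and $I\in\mathcal G$. Suppose that $I\circ\gamma\in\mathcal G$, and multiply $\gamma$ on the right by a generator.

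The function $I(\gamma(\tau\pm1))$ has an expansion with coefficients in $R$, so its constant lies in $R$. The function $I(\gamma(-1/\tau))$ is obtained on the imaginary axis by the substitution $\lambda\mapsto1-\lambda$. So its constant lies in $\mathcal F$, and hence in $R$ by Lemma 2.1. Induction on word length finishes the proof. ∎

*Proof of Theorem 1.1, part 1.* By Lemma 5.1, the functions $I_r$ of §2.2 belong to $\mathcal M$. Hence $\mathrm{CT}(I_r\circ\gamma)\in R$. For the critical values, use
$$
L(f,m)=\frac{(-2\pi i)^m}{(m-1)!}\int_0^{i\infty}f(\tau)\tau^{m-1}d\tau .
$$

An elliptic curve over $\mathbf Q$ is a quotient of a modular curve [BCDT]. Its algebraic de Rham classes pull back to classes of weakly holomorphic forms of weight 2 on the open modular curve. Their periods are the constants $I_1\circ\gamma-I_1=\mathrm{CT}(I_1\circ\gamma)$, with $\gamma$ in the congruence subgroup, and these lie in $R$. ∎

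### 5.2. Non-critical values

We combine the Rankin–Selberg method with Stokes' theorem, as in Beilinson's work on modular curves and in [B2, §9].

*Proof of Theorem 1.1, part 2.* Let $f=\sum a_ne^{2\pi in\tau}$ have character $\epsilon$, and write $m=k+w$ with $w\geq0$. Choose a primitive character $\chi$ with $\chi(-1)=(-1)^m$, whose conductor is a large power of an odd prime not dividing the level. Then $L(f\otimes\chi,1)\ne0$. For $k=2$ this is Rohrlich's theorem [Ro]. For $k\ge3$ it follows from the functional equation and the non-vanishing on $\mathrm{Re}\,s\ge(k+1)/2$ [JS].

Let $N$ be the product of the level and the conductor, and let $\psi=\epsilon\chi$. This is a nontrivial character modulo $N$. Put $f^*=\sum\bar a_ne^{2\pi in\tau}$ and $\tau=x+iy$. Let $G$ be the Eisenstein series of weight $m$ and character $\chi$ with $n$-th coefficient $b_n=\sum_{d\mid n}\chi(d)d^{m-1}$ for $n\geq1$. Define
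$$
H=\sum\frac{\psi(d)\,y^{w+1}}{(c\tau+d)(c\bar\tau+d)^{w+1}},\qquad E_\psi=\sum\frac{\psi(d)}{(c\tau+d)^{w+2}},
$$
where the sums run over $(c,d)\ne(0,0)$ with $N\mid c$. For $w=0$ we use Hecke summation, which is regular because $\psi\neq1$. The series $\pi^{-w-2}E_\psi$ is a holomorphic modular form with algebraic Fourier coefficients.

Rankin's identity [Sh2, Lemma 1] reads
$$
\sum_n a_nb_nn^{-s}=\frac{L(f,s)\,L(f\otimes\chi,s-m+1)}{L(\psi,2s-k-m+2)} .
$$
Unfolding and continuing analytically to $s=m$, we get
$$
\int_{\Gamma_0(N)\backslash\mathfrak H}\overline{f^*}\,G\,H\,y^{k-2}\,dx\,dy=\frac{2\,(m-1)!}{(4\pi)^m}\,L(f,m)\,L(f\otimes\chi,1).\tag{5.1}
$$
It remains to show that the left side is in $R$.

Termwise differentiation gives
$$
\partial_{\bar\tau}H=\frac{i(w+1)}2\,y^w\,\overline{E_{\bar\psi}},\qquad \partial_\tau^{w+1}H=\frac{(w+1)!}{(2i)^{w+1}}\,E_\psi .
$$
Hence
$$
H=c_1\int^\tau E_\psi(z)(\tau-z)^wdz+c_2\,\overline{\int^\tau E_{\bar\psi}(z)(\bar\tau-z)^wdz}+P(\tau).\tag{5.2}
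$$
Here $c_1,c_2\in\mathbf Q(i)$, and $P$ is a polynomial of degree at most $w$. The integrals are formed with the primitives of $E_\psi(z)z^jdz$ and $E_{\bar\psi}(z)z^jdz$ of constant term zero. These primitives belong to $\mathcal M$.

The function $H$ is invariant under the action $(F|\gamma)(\tau)=\psi(d)(c\tau+d)^wF(\gamma\tau)$ of $\Gamma_0(N)$. By part 1, each of the first two terms of (5.2) changes under $\gamma$ by a polynomial with coefficients in $R$. So $P|\gamma-P$ has coefficients in $R$. The linear map $P\mapsto(P|\gamma-P)_\gamma$ is defined over $\overline{\mathbf Q}$. It is injective, because $\mathrm{Sym}^w$ has no $\Gamma_1(N)$-invariants for $w>0$ and $\psi\neq 1$. Therefore $P$ has coefficients in $R$.

By (5.2), the integrand of (5.1) is an $R$-linear combination of forms
$$
(F_1\,G\,\tau^ad\tau)\wedge\overline{(F_2\,f^*\tau^bd\tau)},\qquad 0\le a\le m-2,\quad0\le b\le k-2,
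$$
where each $F_i$ is $1$ or one of the primitives above. By Lemma 5.1 such a form is $d\alpha\wedge\bar\beta$, with $\alpha\in\mathcal M$ and $\beta=F_2f^*\tau^bd\tau$. At every cusp $\alpha$ grows at most polynomially and $\beta$ decays exponentially.

A fundamental domain of $\Gamma_0(N)\cap\Gamma(2)$ is a finite union of translates of the ideal triangle $(0,1,i\infty)$. By Stokes' theorem we are reduced to integrals of $\alpha\bar\beta$ along translates of the imaginary axis. After a change of variable, we may assume that the path is the axis itself.

On the axis, $\overline{F(\tau)}$ equals $\overline{F(-\bar\tau)}$. The operation $F\mapsto\overline{F(-\bar\tau)}$ preserves $\mathcal M$, and the corresponding operation on forms preserves modular differentials. So $\alpha\bar\beta$ agrees on the axis with an element of $\mathcal M$ times a modular differential. By Lemma 5.1 it has a primitive in $\mathcal M$. The integral is the difference of the constant terms of this primitive at two cusps, and so lies in $R$. ∎

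### 5.3. Galois representations

*Proof of Theorem 1.2.* We first work over a large cyclotomic field $K$. Let $\nu:Y\to U_{2g-1}$ be the finite étale scheme of level $N$ structures on the Jacobian of $C$. By Theorem 4.1, $\nu_*\overline{\mathbf Q}_\ell\in\mathcal C_{2g-1}$. The sheaf $H^1(C)$ is $R^1\pi_!$ of a quadratic Kummer sheaf on $U_{2g}$. Hence Lemma 4.2 gives
$$
H^i_c\bigl(Y,H^1(C)^{\otimes k}\bigr)=H^i_c\bigl(U_{2g-1},\nu_*\overline{\mathbf Q}_\ell\otimes H^1(C)^{\otimes k}\bigr)\in\mathcal C_0.\tag{5.3}
$$

For $g\le2$, the scheme $Y$ maps finitely onto the open subset $A^\circ\subset A_g(N)$ of Jacobians of smooth curves. By the trace map, $H^i_c(A^\circ,\mathcal H^{\otimes k})$ is a summand of (5.3).

For $g=1$ we have $A^\circ=A_1(N)$. For $g=2$, the complement of $A^\circ$ is the smooth divisor of products of two elliptic curves. It is the image, under a finite map, of a disjoint union of products of components of $A_1(N)$. On these products $\mathcal H$ splits as the sum of the two pullbacks. So the cohomology of the complement lies in $\mathcal C_0$, by the case $g=1$ and the Künneth formula. By excision, $H^i_c(A_g(N),\mathcal H^{\otimes k})\in\mathcal C_0$ in both cases.

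Let $\sigma$ be a constituent of this module over $\mathbf Q$, and let $\sigma_0$ be a constituent of its restriction to $K=\mathbf Q(\mu_M)$. For $M$ sufficiently divisible, a Tate twist $\sigma_0(r)$ is a constituent of $H^*_c(X_{n,M}\otimes_K\overline{\mathbf Q},\overline{\mathbf Q}_\ell)$ for some $n$. By Frobenius reciprocity, $\sigma(r)$ is a constituent of the induced module, which is $H^*_c(X_{n,M}\otimes_{\mathbf Q}\overline{\mathbf Q},\overline{\mathbf Q}_\ell)$. ∎
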